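\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Trapping scaling and amplitude law for weakly unstable 2D shear flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how far a weakly unstable shear flow departs from its laminar state. Let $\mu$ be the distance to the stability boundary. For the 2D Euler equations near the Kolmogorov flow, and near a class of mixing layers, the instability reaches an amplitude of order $\mu^2$ and never exceeds this order. This is the trapping scaling. For the Navier--Stokes equations near the Kolmogorov flow with small viscosity $\nu$, we prove the amplitude law $q(t)^{3/2}\sim\Lambda\mu(1-e^{-3\nu t/2})$ for all times after an initial stage, with an explicit constant $\Lambda$. It contains the $t^{2/3}$ growth predicted by nonlinear critical layer theory.
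\end{abstract}

\section{Introduction}

Our subject is the vorticity equation on the torus $D=\T_{2\pi/\alpha}\times\T_{2\pi}$,
\begin{equation}\label{NS}
\partial_t\Omega+u\cdot\nabla\Omega=\nu\Delta\Omega+\nu\cos y,\qquad u=(-\partial_y\Psi,\partial_x\Psi),\qquad -\Delta\Psi=\Omega,
\end{equation}
with viscosity $\nu\ge0$. The Kolmogorov flow $\Omega=\Psi=\cos y$, $u=(\sin y,0)$ is a steady solution. For $\alpha\ge1$ it is stable at every $\nu>0$, while for $\alpha<1$ it is unstable when $\nu$ is small \cite{MS,Iud,Mar}. We work just inside the unstable range:
\[
0<\mu:=1-\alpha^2\ll1 .
\]
The unstable mode is then close to $\cos\alpha x$, and its inviscid growth rate is of order $\mu$.

At fixed viscosity, the outcome of a weak instability is described by bifurcation theory \cite{Iud}. That description is not uniform as $\nu\to0$, because the neutral mode is embedded in the continuous spectrum of the linearized Euler operator. This leads to the saturation problem:
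\smallskip

{\it How large does a weak instability become when the viscosity is small or zero?}
\smallskip

Formal asymptotic theory gives two predictions.
\begin{itemize}
\item Without viscosity, growth stops at an amplitude of order $\mu^2$, when the turnover rate in the cat's eyes matches the growth rate. This \emph{trapping scaling} was found for plasmas \cite{OWM,Cra} and for shear flows \cite{CS,GL}; see the review \cite{BMT}.
\item With a small viscosity, the amplitude goes on growing slowly, like $t^{2/3}$ \cite{HS,CS,GH}.
\end{itemize}
To our knowledge, neither has been proved for a shear flow. The closest rigorous results are the following.
\begin{itemize}
\item Linear instability implies nonlinear instability \cite{Gre,BGS,Lin2,FPS}. These theorems do not determine how the size reached depends on $\mu$.
\item Shepherd \cite{She} bounded the size of an instability by comparison with an Arnold-stable flow. These bounds do not identify the trapping exponent.
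\item For $\alpha\geq1$, Li, Wei and Zhang \cite{LWZ} proved sharp linear decay estimates, including the marginal case $\alpha=1$. See also \cite{LX}, and \cite{CJWZ} for the nonlinear problem in the stable range.
\end{itemize}

We begin with the trapping scaling for \eqref{NS}. The symbols $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $L^2$ with the normalized measure. We consider smooth solutions which have mean zero and are even, $\Omega(-x,-y)=\Omega(x,y)$. Both properties are preserved in time. Write
\begin{equation}\label{dec}
\Omega=(1+p(t))\cos y+q(t)\cos\alpha x+h,\qquad h\perp\cos y,\ \cos\alpha x,
\end{equation}
and assume that
\begin{equation}\label{data}
q(0)=\eps\in(0,\mu^3],\qquad |p(0)|\le\eps,\qquad \|h(0)\|\le\tfrac12\mu^{1/2}\eps .
\end{equation}

\begin{theorem}\label{T1}
There exist $\mu_0,c,C>0$ such that the following holds for $0<\mu\le\mu_0$, $\nu\ge0$ and all data satisfying \eqref{data}.
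\begin{itemize}
\item[1.] For all $t\ge0$ we have $q(t)>0$ and
\begin{gather*}
q(t)^{3/2}\le C\big(\mu^3+\mu\min(\nu t,1)\big),\\
\|h(t)\|\le C\mu^{1/2}q(t),\qquad |p(t)|\le C\big(\eps+\sup_{s\le t}q(s)^2\big).
\end{gather*}
\item[2.] If $\nu\le c\mu^3$, then $q(t)\ge c\mu^2$ for some $t\le C\mu^{-1}\log(1/\eps)$.
\end{itemize}
In particular, $c\mu^2\le\sup_{t\ge0}q(t)\le C\mu^2$ when $\nu=0$.
\end{theorem}

In the viscous stage we obtain the exact asymptotics. For $Q\ge0$ and $z<Q$, put $Y_Q(X,z)=\big(2(Q\cos X-z)\big)_+^{1/2}$ and
\begin{equation}\label{IJ}
I_Q(z)=2\int_0^{2\pi}Y_Q\,dX,\qquad J_Q(z)=2\int_0^{2\pi}Y_Q\cos X\,dX .
\end{equation}
We define
\[
\Lambda=\pi^2\Big(\int_{-\infty}^1\frac{J_1(z)^2}{I_1(z)}\,dz\Big)^{-1},\qquad t_*=\Big(\frac1\mu+\frac{\mu^2}{\nu}\Big)\log\frac1\eps .
\]
The integral converges, since $J_1^2/I_1=O(|z|^{-3/2})$ as $z\to-\infty$.

\begin{theorem}\label{T2}
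For every $\eta>0$ there exists $N$ with the following property. If $0<\mu\le\mu_0$, $\nu>0$, $N\nu t_*\le1$ and \eqref{data} holds, then
\[
\Big|\frac{q(t)^{3/2}}{\Lambda\mu\,(1-e^{-3\nu t/2})}-1\Big|\le\eta\qquad\text{for all }t\ge Nt_* .
\]
\end{theorem}

The trapping scaling is not special to the sine profile. Let $U$ be smooth and odd on $[-1,1]$, with $U'(0)>0$ and $U>0$ on $(0,1]$. Assume that $K=-U''/U$ is positive on $[-1,1]$, and that the Dirichlet operator $-\partial_y^2-K$ has a negative lowest eigenvalue $-\alpha_c^2$, with eigenfunction $\phi>0$. The mixing layer $U=\tanh(Ly)$ with $L$ large is an example. Such flows are unstable for $\alpha<\alpha_c$ \cite{Lin1}. Consider \eqref{NS} with $\nu=0$ in the channel $\T_{2\pi/\alpha}\times(-1,1)$, with $\Psi=0$ on the walls, and write
\[
\Psi=\Psi_*+\psi,\qquad \Omega=\Omega_*+\omega,\qquad \Psi_*(y)=\int_y^1U,\qquad \Omega_*=U'.
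\]

\begin{theorem}\label{T3}
There exist $\mu_0,c,C>0$, depending only on $U$, such that the following holds for $\mu=\alpha_c^2-\alpha^2\in(0,\mu_0]$.
\begin{itemize}
\item[1.] Every smooth solution with $\eps=\|\omega(0)\|\le c$ satisfies
\[
\sup_{t\ge0}\|\omega(t)\|\le C(\mu^2+\eps^{4/5}).
\]
\item[2.] If $\psi(0)=\eps\phi(y)\cos\alpha x$ with $0<\eps\le\mu^3$, then $\|\psi(t)\|\ge c\mu^2$ for some $t\le C\mu^{-1}\log(1/\eps)$.
\end{itemize}
\end{theorem}

\noindent{\bf Some remarks:}
\begin{itemize}
\item[1.] Theorem \ref{T2} gives $q\sim(\frac32\Lambda\mu\nu t)^{2/3}$ for $t_*\ll t\ll\nu^{-1}$, and $q\sim(\Lambda\mu)^{2/3}$ for $t\gg\nu^{-1}$. Thus the limits $\nu\to0$ and $t\to\infty$ do not commute: the amplitude is at most of order $\mu^2$ in one order, and is of order $\mu^{2/3}$ in the other.
\item[2.] The hypothesis $N\nu t_*\le1$ says that $(\nu/\mu+\mu^2)\log(1/\eps)$ is small. It puts no restriction on the ratio $\nu/\mu^3$.
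\item[3.] The first part of Theorem \ref{T3} needs no symmetry of the perturbation. The other statements concern even solutions. We do not identify the constant in the inviscid law, and we do not treat the plasma version of the problem.
\end{itemize}

Throughout, $c$ and $C$ denote positive constants independent of $\mu,\nu,\eps$ and $t$, and $A\lesssim B$ means $A\le CB$.

\section{Outline of the proof and main ideas}

\subsection{The marginal mode}
Our argument resembles the treatment of the case $\alpha=1$ in \cite{LWZ}. There the solution is split into the neutral mode and a remainder. The remainder is measured by $\la f,(1+\Delta^{-1})f\ra$, for which the nonlocal linearized operator is accretive. The neutral mode is recovered by pairing the equation with a regularization of $1/\sin y$ at the critical layers.

We apply this quadratic form, and a similar pairing, to the nonlinear equation with $\alpha<1$. The quadratic form is the difference of enstrophy and energy, which goes back to \cite{Iud,Arn,Mar}. It now has one negative direction, and it confines the solution to the cone $\|h\|\lesssim\mu^{1/2}q$. The pairing is no longer an exact integral of the motion, but it becomes monotone. With a layer width $\ell$ adapted to the amplitude, it gives all our lower bounds.

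\subsection{Upper bound}
If $q$ is large, then $\cos y+q\cos\alpha x$ exceeds $1$ by about $q$ on a set of measure $q^{1/2}$. Vorticity is transported, so $h$ has to cancel this excess, which costs $\|h\|\gtrsim q^{5/4}$. Inside the cone this forces $q\lesssim\mu^2$. Viscosity relaxes the constraint at a rate controlled by the dissipation. Higher Casimirs were used in a related way on the square torus in \cite{WS,Elg}.

\subsection{Amplitude equation}
The two-sided bounds give compactness after rescaling the critical layer. In the limit, the correction to the vorticity is constant on the streamlines of the cat's eye. The Casimirs determine its profile by the Prandtl--Batchelor principle \cite{Bat}, as in the formal theory \cite{BB,HS,CS}. The pairing with $1/\sin y$ then closes the equation for $q$.

\section{Energy estimate and critical layer estimate}

Until Section 6 we consider \eqref{NS} on the torus, with \eqref{data} and $\mu\le1/2$. Let $\omega=\Omega-\cos y$, $\psi=\Psi-\cos y$ and $S=1+\Delta^{-1}$. The frequencies $n$ of $h$ satisfy $|n|^2\ge3/2$, so $1/3\le S\le1$ on such functions. Set
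\[
g=\Omega-\Psi=S\omega=-\frac{\mu}{\alpha^2}\,q\cos\alpha x+Sh .
\]
Since $u\cdot\nabla\Psi=0$, the equation reads
\begin{equation}\label{eq}
\partial_t\omega+u\cdot\nabla g=\nu\Delta\omega .
\end{equation}

\begin{lemma}\label{Len}
Let $F=-\la\omega,g\ra=\frac{\mu}{2\alpha^2}q^2-\la h,Sh\ra$. Then
\begin{equation}\label{en}
F'+2\alpha^2\nu F=2\nu\mathcal D,\qquad\text{where }\ \mathcal D\ge\tfrac19\|\nabla h\|^2 .
\end{equation}
Moreover $F>0$, and $r=(F/\mu)^{1/2}$ satisfies, for $s\le t$,
\begin{equation}\label{cone}
r(0)\ge\eps/2,\qquad r(t)\ge e^{-\nu(t-s)}r(s),\qquad r\le q,\qquad \|h\|^2\le3\mu q^2 .
\end{equation}
If $M=\sup_{[0,T]}q$ is smaller than an absolute constant, then $|p|\lesssim\eps+M^2$ on $[0,T]$.
\end{lemma}

\begin{proof}
By \eqref{eq}, $F'=-2\nu\la g,\Delta\omega\ra=2\nu\la\nabla h,S\nabla h\ra-\nu\mu q^2$. This is \eqref{en} with $\mathcal D=\la\nabla h,S\nabla h\ra-\alpha^2\la h,Sh\ra$. The lower bound on $\mathcal D$ follows from $|n|^2\ge3/2$. By \eqref{data}, $F(0)\ge\mu\eps^2/4$. Hence $F$ stays positive, $q$ cannot vanish, and \eqref{cone} follows.

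Next, $\|\nabla\Psi\|^2=\frac12+e$ with $e=p+\|\nabla\psi\|^2$. The energy balance gives
\[
e'=-2\nu\la\Omega,\omega\ra=-\nu e+\nu\big(\|\nabla\psi\|^2-2\|\omega\|^2\big).
\]
Since $\|\nabla\psi\|^2+\|\omega\|^2\lesssim p^2+q^2$, we get $|p(t)|\lesssim\eps+M^2+\sup_{[0,t]}p^2$. A continuity argument finishes the proof.
\end{proof}

We split the velocity as $u=(1+p)(\sin y,0)+v$, where
\[
v=(0,-\alpha^{-1}q\sin\alpha x)+v^h
\]
and $v^h$ is generated by $h$. The trace theorem and \eqref{cone} give
\begin{equation}\label{v}
\sup_y\|v^h(\cdot,y)\|_{L^2_x}\lesssim\|h\|,\qquad \sup_y\|v(\cdot,y)\|_{L^2_x}\lesssim q .
\end{equation}

Fix a smooth even function $\chi_0$ supported in $[-1,1]$, equal to $1$ near $0$, with $\int\chi_0=0$. Then $\Theta(Y)=\int_0^Y\chi_0$ is odd and compactly supported. For $0<\ell\le1$ define the periodic functions
\[
\chi(y)=\chi_0\Big(\frac y\ell\Big)+\chi_0\Big(\frac{y-\pi}{\ell}\Big),\qquad \zeta=\frac{1-\chi(y)}{\sin y}\,\sin\alpha x,
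\]
and let $V=-\la\omega,\zeta\ra=-\la h,\zeta\ra$.

\begin{lemma}\label{Lcl}
We have $|V|\lesssim(\mu/\ell)^{1/2}q$ and
\begin{equation}\label{vir}
V'=\alpha(1+p)\Big(\frac{\mu q}{2\alpha^2}+\la Sh,\chi\cos\alpha x\ra\Big)+\mathcal R ,
\end{equation}
where
\begin{align}
|\la Sh,\chi\cos\alpha x\ra|&\lesssim\min\big(\ell^{1/2}\mu^{1/2}q,\ \ell^{3/2}\|\nabla h\|\big),\label{R0}\\
|\mathcal R|&\lesssim(q\ell^{-3/2}+\nu\ell^{-5/2})\,\mu^{1/2}q,\label{R1}\\
|\mathcal R|&\lesssim(q\ell^{-1/2}+\nu\ell^{-3/2})\|\nabla h\|+\mu q^2\ell^{-1/2}.\label{R2}
\end{align}
\end{lemma}

\begin{proof}
The function $\beta=(1-\chi)/\sin y$ is smooth, and $\|\beta^{(k)}\|_{L^2}\lesssim\ell^{-k-1/2}$ for $k=0,1,2$. This gives the bound on $V$. By \eqref{eq},
\[
V'=-\alpha(1+p)\la g,(1-\chi)\cos\alpha x\ra+\mathcal R,\qquad \mathcal R=\la v\cdot\nabla g,\zeta\ra-\nu\la\Delta h,\zeta\ra .
\]
We have $\la g,\cos\alpha x\ra=-\mu q/(2\alpha^2)$. Since $\chi$ has mean zero, $\la g,\chi\cos\alpha x\ra=\la Sh,\chi\cos\alpha x\ra$. This proves \eqref{vir}.

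For \eqref{R0}, note that $\|\chi\|\lesssim\ell^{1/2}$ and that $\chi$ has a periodic primitive with norm $O(\ell^{3/2})$. For \eqref{R1}, move all derivatives onto $\zeta$, and use \eqref{v} and $\|g\|\lesssim\mu^{1/2}q$. For \eqref{R2}, use \eqref{v} and $\|\nabla g\|\lesssim\|\nabla h\|+\mu q$, and integrate by parts once in the viscous term.
\end{proof}

\section{Bounds on the amplitude}

\subsection{Upper bound}

\begin{proposition}\label{Pup}
There exist $K_0\ge1$ and $w_0>0$ such that the following holds for small $\mu$. If $K_0\mu\le w\le w_0$ and $T<\infty$ is the first time at which $q=w^2$, then
\begin{equation}\label{up}
w^7\lesssim\min(\nu T,1)\sup_{[0,T]}F .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{Len}, $|p|\le w^2/4$ and $\|h\|^2\le3\mu w^4$ on $[0,T]$. Let
\[
f=(\Omega-1)_+,\qquad Z=\|f\|^2,\qquad \Omega^\flat=\Omega-h .
\]
At time $T$ we have $\Omega^\flat-1\ge3w^2/8$ on the set where $|y|\le w/2$ and $\cos\alpha x\ge3/4$. Therefore
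\begin{equation}\label{Zlow}
w^5\lesssim Z(T)+\mu w^4 .
\end{equation}

The transport term does not change $Z$, so $Z'=2\nu\la f,\Delta\omega\ra$. We use
\[
\Delta\omega=-\alpha^2\omega-\mu p\cos y+\alpha^2h+\Delta h .
\]
Since $\omega\ge\Omega-1$, we have $\la f,\omega\ra\ge Z$. Also
\[
\la f,\Delta h\ra=-\la1_{\Omega>1}(\nabla\Omega^\flat+\nabla h),\nabla h\ra\le\|1_{\Omega>1}\nabla\Omega^\flat\|\,\|\nabla h\| .
\]
Here $|\nabla\Omega^\flat|^2\lesssim1-\cos y+w^4$. The set where $1-\cos y\le4w^2$ has measure $O(w)$. On the remaining part of $\{\Omega>1\}$ we have $|h|\ge(1-\cos y)/2\ge2w^2$, so $|\nabla\Omega^\flat|^2\lesssim h^2/w^2$ there. Hence
\[
\|1_{\Omega>1}\nabla\Omega^\flat\|^2\lesssim w^3+\mu w^2\lesssim w^3 .
\]
Young's inequality now gives
\[
Z'\le-\alpha^2\nu Z+C\nu\mu w^4+C\nu w^{3/2}\|\nabla h\| .
\]

Multiplying \eqref{en} by $e^{-\alpha^2\nu(T-t)}$ and integrating, we find
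\[
\nu\int_0^Te^{-\alpha^2\nu(T-t)}\|\nabla h\|^2dt\lesssim\sup_{[0,T]}F .
\]
Since $Z(0)\lesssim\eps^2\le\mu w^4$, the Cauchy--Schwarz inequality yields
\[
Z(T)\lesssim\mu w^4+w^{3/2}\Big(\min(\nu T,1)\sup_{[0,T]}F\Big)^{1/2}.
\]
Insert this in \eqref{Zlow}. For $K_0$ large the terms $\mu w^4$ are absorbed, and \eqref{up} follows.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
In \eqref{up} we have $F\le\mu w^4$. So a level $w^2$ with $K_0\mu\le w\le w_0$ can be reached by time $t$ only if $w^3\lesssim\mu\min(\nu t,1)$. For $\mu_0$ small, the level $w_0^2$ is therefore never reached. Together with Lemma \ref{Len}, this proves the first part.

For the second part, take $\ell=\kappa\mu$ and assume $\nu\le\kappa^3\mu^3$. As long as $q\le\kappa^2\mu^2$, the right sides of \eqref{R0} and \eqref{R1} are $O(\kappa^{1/2}\mu q)$. Fix $\kappa$ small. Then, during this time,
\begin{equation}\label{ode}
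V'\ge c\mu q,\qquad |V|\le Cq,\qquad q\ge c\eps e^{-\nu t}.
\end{equation}
As $\nu\ll\mu$ and $|V(0)|\lesssim\eps$, these inequalities give $V\ge\eps$ at a time $t_1\le C/\mu$. From then on $V'\ge c\mu V$, so $q(t)\gtrsim\eps e^{c\mu(t-t_1)}$. Hence $q$ reaches $\kappa^2\mu^2$ before the time $C\mu^{-1}\log(1/\eps)$.\qed

\subsection{Lower bound in the viscous stage}

\begin{lemma}\label{Lgr}
There exists $\theta_0\in(0,1)$ with the following property. Let $\nu>0$,
\[
\max(\mu,\nu^{1/3})\le\ell\le\theta_0\mu^{1/3},\qquad \tau=\ell^3/(\mu\nu).
\]
If $q\le\ell^2$ on $[0,t]$, then $q(t)\gtrsim\eps e^{ct/\tau}$, and
\[
q(t)\gtrsim r(t_1)\,e^{c(t-t_1)/\tau}\qquad\text{for }0\le t_1\le t-\tau .
\]
\end{lemma}

\begin{proof}
By \eqref{vir}, \eqref{R0}, \eqref{R2} and \eqref{en},
\[
V'\ge c\mu q-C\ell^{3/2}\|\nabla h\|,\qquad r'\ge\frac{\nu\|\nabla h\|^2}{9\mu r}-\nu r .
\]
Let $\mathcal L=V+A\ell^3\nu^{-1}r$. Minimizing over the value of $\|\nabla h\|$, we get
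\[
\mathcal L'\ge c\mu q-CA^{-1}\mu r-A\ell^3r .
\]
Recall that $r\le q$, $r(0)\ge\eps/2$, $|V|\lesssim q$ and $\ell^3\ge\nu$. Choosing first $A$ large and then $\theta_0$ small, we obtain
\[
\mathcal L'\gtrsim\mu q,\qquad \mathcal L(0)\ge\ell^3\nu^{-1}\eps,\qquad \mathcal L\lesssim\ell^3\nu^{-1}q .
\]
Thus $\mathcal L'\ge c\mathcal L/\tau$, which gives the first claim. Since $\nu\tau\le1$, \eqref{cone} gives $q\gtrsim r(t_1)$ on $[t_1,t_1+\tau]$. Therefore $\mathcal L(t_1+\tau)\gtrsim\ell^3\nu^{-1}r(t_1)$, and the second claim follows.
\end{proof}

\begin{proposition}\label{Plow}
There exists $N_0$ such that $q(T)^{3/2}\gtrsim\mu\nu T$ whenever $N_0t_*\le T\le\nu^{-1}$.
\end{proposition}

\begin{proof}
Let $W=(\mu\nu T)^{1/3}$, so that $N_0(\mu^3+\nu)\le W^3\le\mu$. We shall choose $\theta\le\theta_0$ small and then $N_0$ large. Put $\ell_j=2^{-j}\theta W$ for $0\le j\le m$, where $m$ is determined by
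\[
K_0\max(\mu,\nu^{1/3})\le\ell_m<2K_0\max(\mu,\nu^{1/3}).
\]
Let $T_j$ be the first time at which $q=\ell_j^2$. By Lemma \ref{Lgr}, each $T_j$ is finite and $T_m\le Ct_*\le T/2$.

If $T_j\le T$, then $\sup_{[0,T_j]}F\le e^2\mu\,r(T_j)^2$ by \eqref{cone}. So \eqref{up} gives
\begin{equation}\label{rj}
r(T_j)^2\gtrsim\ell_j^7/W^3 .
\end{equation}
For $j\ge1$, Lemma \ref{Lgr} with $\ell=\ell_{j-1}$ and $t_1=T_j$ then yields
\[
T_{j-1}-T_j\lesssim T\,(\ell_j/W)^3\log(W/\ell_j).
\]
The sum of the right sides is $O(T\theta^3\log(2/\theta))$. For $\theta$ small, descending induction therefore shows that $T_0\le T$. Finally, \eqref{cone} and \eqref{rj} give $q(T)\ge e^{-1}r(T_0)\gtrsim W^2$.
\end{proof}

\section{The amplitude equation}

\subsection{The limit in the critical layer}
In the next statement all parameters depend on an index $n$, which we mostly suppress.

\begin{proposition}\label{Plim}
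Consider a sequence of solutions as in Theorem \ref{T1} with $\nu>0$, and intervals $[t_0,t_0+T]$. Assume that $T/t_*\to\infty$, that $\nu T\le1$, and that either $t_0=0$ or $\nu T=1/2$. Let
\[
w=(\mu\nu T)^{1/3},\qquad Q_n(s)=w^{-2}q(t_0+Ts).
\]
Along a subsequence, $\nu T\to b$ and $Q_n\to Q$ uniformly on $[0,1]$. On the set $\{Q>0\}$,
\begin{equation}\label{amp}
\frac{d}{ds}Q^{3/2}=\frac32\big(\Lambda-b\,Q^{3/2}\big).
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1.} Rescaling.
\smallskip

The hypotheses imply
\begin{equation}\label{par}
w\to0,\qquad \frac\mu w\to0,\qquad \frac\nu\mu\to0,\qquad \frac{\nu}{w^3}=\frac1{\mu T}\to0 .
\end{equation}
We use the variables $s=(t-t_0)/T$, $X=\alpha x\in\T_{2\pi}$ and $Y=y/w\in[-\pi/w,\pi/w]$. The symbols $\nabla$, $\Delta$ and $\|\cdot\|$ keep their original meaning. Theorem \ref{T1} and \eqref{en} give, uniformly in $s$,
\begin{equation}\label{bd}
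\begin{gathered}
Q_n\lesssim1,\qquad \frac{p}{w^2}\to0,\\
\iint\Big|\frac{h}{w^2}\Big|^2dXdY\lesssim\frac\mu w,\qquad \int_0^1\|\nabla h\|^2ds\lesssim\mu^2w .
\end{gathered}
\end{equation}
Thus $\nabla h/\mu$, extended by zero, is bounded in $L^2(ds\,dXdY)$. Along a subsequence,
\[
R_n:=\partial_yh/\mu\rightharpoonup R\qquad\text{in }L^2\big((0,1)\times\T_{2\pi}\times\R\big).
\]
By the trace theorem, $\sup_y\|\nabla\Delta^{-1}h\|_{L^2_x}\lesssim\|\nabla h\|$. Hence $\nabla(g-h)/\mu\to0$ in $L^2(ds\,dXdY)$ on sets where $Y$ is bounded. On such sets, $\partial_yg/\mu=\partial_ySh/\mu$ also converges weakly to $R$.
\smallskip

{\bf Step 2.} The Casimirs.
\smallskip

Let $\Gamma$ be smooth and vanish near $-\infty$, with $\Gamma''$ compactly supported. Put
\[
\Sigma_n=(\Omega-1)/w^2,\qquad \sigma_n=Q_n\cos X-Y^2/2 .
\]
By \eqref{bd}, $\Sigma_n-\sigma_n\to0$ in $L^2(dXdY)$ for bounded $Y$, and $\Sigma_n\le C-cY^2+h/w^2$. So for $|Y|$ larger than a constant, $\Gamma$ and its derivatives vanish at $\Sigma_n$ unless $h/w^2\ge cY^2\ge1$. In that region,
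\[
|\Gamma(\Sigma_n)|+|\Gamma'(\Sigma_n)|+(1+Y^2)|\Gamma''(\Sigma_n)|^2\lesssim|h/w^2|^2 .
\]
Consequently, uniformly in $s$,
\begin{equation}\label{conv}
\begin{gathered}
\Gamma(\Sigma_n)-\Gamma(\sigma_n)\to0,\quad \Gamma'(\Sigma_n)-\Gamma'(\sigma_n)\to0\quad\text{in }L^1(dXdY),\\
(1+|Y|)\big(\Gamma''(\Sigma_n)-\Gamma''(\sigma_n)\big)\to0\quad\text{in }L^2(dXdY).
\end{gathered}
\end{equation}

Define
\[
\mathcal C_n=\iint\Gamma(\Sigma_n)\,dXdY,\qquad \Phi(Q)=\iint\Gamma(Q\cos X-Y^2/2)\,dXdY .
\]
Then $\mathcal C_n=\Phi(Q_n)+o(1)$ uniformly. By \eqref{NS} and $\nu T=w^3/\mu$,
\begin{align*}
\frac{d\mathcal C_n}{ds}={}&-\nu T\iint\Gamma'(\Sigma_n)\Big(\frac{p\cos y}{w^2}+\alpha^2Q_n\cos X\Big)dXdY\\
&-\iint\Gamma''(\Sigma_n)\frac{\nabla\Omega}{w}\cdot\frac{\nabla h}{\mu}\,dXdY .
\end{align*}
In the last integral,
\[
\frac{\nabla\Omega}{w}=\Big(O(w),\,-(1+p)\frac{\sin(wY)}{w}\Big)+\frac\mu w\,\frac{\nabla h}{\mu}.
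\]
Using \eqref{par}--\eqref{conv}, we obtain
\begin{equation}\label{cas}
\frac{d\mathcal C_n}{ds}=-bQ_n\Phi'(Q_n)+\iint\Gamma''(\sigma_n)YR_n\,dXdY+o(1)\quad\text{in }L^1(0,1).
\end{equation}
Thus $\Phi(Q_n)$ is the sum of a bounded sequence in $H^1(0,1)$ and a sequence tending uniformly to zero.

With $J_Q$ as in \eqref{IJ}, extended by zero for $z\geq Q$, we have
\[
\Phi'(Q)=\int\Gamma''(z)J_Q(z)\,dz .
\]
If $Q>0$ and $z<Q$, then $J_Q(z)>0$, because $Y_Q$ is a nondecreasing, nonconstant function of $\cos X$. Take one $\Gamma$ for which $\Gamma''\ge0$ is nontrivial and supported in $(-\infty,0)$. Then $\Phi'>0$ on $(0,\infty)$. It follows that $Q_n\to Q$ uniformly along a subsequence, and that $Q$ is locally $H^1$ on $\{Q>0\}$.

Let $\sigma=Q\cos X-Y^2/2$. Passing to the limit in \eqref{cas}, we get for every $\Gamma$, almost everywhere on $\{Q>0\}$,
\begin{equation}\label{cas2}
(Q'+bQ)\int\Gamma''(z)J_Q(z)\,dz=\iint\Gamma''(\sigma)YR\,dXdY .
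\end{equation}

{\bf Step 3.} The profile across streamlines.
\smallskip

Let $\xi(s,X,Y)$ be smooth with compact support in $\{0<s<1,\ Y>0\}$. Multiply \eqref{eq} by $(\mu w\sin y)^{-1}\partial_Y\xi$ and integrate in $s,X,Y$.

By \eqref{bd}, the time derivative contributes $O(1/(\mu T))$ and the viscous term contributes $O(\nu/\mu+\nu/w^3)$. By \eqref{v}, the term $v^h\cdot\nabla g$ contributes $O(\mu^{1/2})$. All of these tend to zero. After integrating by parts in the shear term, what remains is
\[
\iiint\frac{\partial_yg}{\mu}\Big(\alpha(1+p)\partial_X\xi-\frac{Q_n\sin X}{\alpha}\,\frac{w}{\sin(wY)}\,\partial_Y\xi\Big)ds\,dXdY .
\]
Therefore
\[
\iiint\frac RY\,\big(Y\partial_X\xi-Q\sin X\,\partial_Y\xi\big)\,ds\,dXdY=0 .
\]
In the coordinates $(X,\sigma)$ on $\{Y>0\}$, this says that $\partial_X(R/Y)=0$ for almost every $s$. Each level set of $\sigma$ in $\{Y>0\}$ is connected. Hence $R=Y\rho(s,\sigma)$ there, for some function $\rho$. Since $h$ is even, the same formula holds for $Y<0$.

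Changing variables, we find $\iint\rho^2I_Q\,dz\,ds=\|R\|_{L^2}^2<\infty$, and the right side of \eqref{cas2} equals $\int\Gamma''\rho I_Q\,dz$. As $\Gamma''$ is an arbitrary test function, we conclude that on $\{Q>0\}$
\begin{equation}\label{PB}
\rho(s,z)=(Q'+bQ)\,\frac{J_Q(z)}{I_Q(z)}\qquad\text{for a.e. }s\text{ and }z<Q(s).
\end{equation}

The function $-\Omega(\pi/\alpha-x,y+\pi)$ is another even solution of \eqref{NS}, with the same $p$ and $q$. Its layer at $y=0$ is the layer of $\Omega$ at $y=\pi$. After passing to a further subsequence, the second layer is therefore described by the same formula \eqref{PB}.
\smallskip

{\bf Step 4.} The solvability condition.
\smallskip

Apply Lemma \ref{Lcl} with $\ell=Lw$, where $L\ge1$ is fixed. The layer at $y=0$ contributes
\[
\frac{\la Sh,\chi_0(y/\ell)\cos\alpha x\ra}{\mu w^2}=-\frac1{4\pi^2}\iint\frac{\partial_ySh}{\mu}\,L\Theta(Y/L)\cos X\,dXdY .
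\]
This converges weakly in $L^2(0,1)$ to $-\frac1{4\pi^2}\int\rho J^L\,dz$, where
\[
J^L=2\int_0^{2\pi}L\Theta(Y_Q/L)\cos X\,dX .
\]
By the symmetry in Step 3, the layer at $y=\pi$ has the same limit on $\{Q>0\}$.

Divide \eqref{vir} by $\mu w^2$ and integrate against a smooth function $\vartheta(s)$ with compact support in $(0,1)\cap\{Q>0\}$. The left side is $O(1/(\mu T))$. By \eqref{R2} and \eqref{bd}, the term $\mathcal R$ contributes $O(L^{-1/2})+o(1)$. Hence
\begin{equation}\label{solv}
\Big|\int\vartheta\Big(\frac Q2-\frac1{2\pi^2}\int\rho J^L\,dz\Big)ds\Big|\le C_\vartheta L^{-1/2}.
\end{equation}

Since $\Theta(Y)=Y$ near $0$, we have $J^L\to J_Q$ pointwise as $L\to\infty$. The functions $L\Theta(\cdot/L)$ are uniformly Lipschitz and vanish at $0$, and $\cos X$ has mean zero. This gives
\[
|J^L|\lesssim\min\big(I_Q(z),(1+|z|)^{-1/2}\big).
\]
Also $I_Q(z)\gtrsim|z|^{1/2}$ for $z\le-C$. So $\int\sup_L|J^L|^2I_Q^{-1}dz\lesssim1$, and dominated convergence applies in \eqref{solv}. Using \eqref{PB} and the substitution $z=Qz'$, we arrive at
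\[
\pi^2Q=(Q'+bQ)\int_{-\infty}^Q\frac{J_Q^2}{I_Q}\,dz=(Q'+bQ)\,Q^{3/2}\,\frac{\pi^2}{\Lambda}.
\]
This is \eqref{amp}.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
We first treat $t\le\nu^{-1}$. Take any sequence of solutions and times $T$ with $T/t_*\to\infty$ and $\nu T\le1$, and apply Proposition \ref{Plim} with $t_0=0$. We have $Q(0)=0$, because $\eps\le\mu^3\ll w^2$. Proposition \ref{Plow} gives $Q(s)\gtrsim s^{2/3}$ for $s\in(0,1]$. By \eqref{amp},
\[
Q(1)^{3/2}=\Lambda\,\frac{1-e^{-3b/2}}{b},
\]
where the quotient equals $3/2$ if $b=0$. Since $q(T)^{3/2}=\mu\nu T\,Q_n(1)^{3/2}$, the ratio in the theorem tends to $1$ along a subsequence. By contradiction, the theorem holds for $Nt_*\le t\le\nu^{-1}$.

For later times, let
\[
d(t)=\mu^{-1}q(t)^{3/2}-\Lambda(1-e^{-3\nu t/2}),
\]
and fix $0<\eta'<\frac12\Lambda(1-e^{-3/4})$. It suffices to show that $|d|\le\eta'$ on $[\nu^{-1},\infty)$ when $\nu t_*$ is small. Suppose this fails along a sequence with $\nu t_*\to0$. By the first part, eventually $|d|<\eta'$ on $[(2\nu)^{-1},\nu^{-1}]$. Let $t'>\nu^{-1}$ be the first later time at which $|d|=\eta'$.

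Apply Proposition \ref{Plim} with $T=(2\nu)^{-1}$ and $t_0=t'-T$. On this interval $|d|\le\eta'$, so $Q>0$ on $[0,1]$. Equation \eqref{amp} then gives $d(t')=e^{-3/4}d(t_0)+o(1)$. This contradicts $|d(t')|=\eta'\ge|d(t_0)|$.\qed

\section{Mixing layers}

This section proves Theorem \ref{T3}. Constants may depend on $U$.

\subsection{Coercive estimate}
Let $H=-\Delta-K$ with Dirichlet conditions. We decompose
\[
\psi=\psi_c+\psi_e+\psi_s,\qquad \psi_c=\operatorname{Re}(qe^{i\alpha x})\phi(y),\qquad h=-\Delta(\psi_e+\psi_s).
\]
Here $\psi_c$ is the orthogonal projection of $\psi$ onto the span of $e^{\pm i\alpha x}\phi$, and $\psi_e$ is the part of $\psi$ which is independent of $x$ and even in $y$. The three subspaces are orthogonal and invariant under $H$. Since $H\psi_c=-\mu\psi_c$,
\[
\omega=(K-\mu)\psi_c+h,
\]
and $\|\omega\|$ is comparable to $|q|+\|h\|$.

On the third subspace, $H\ge c>0$ for small $\mu$. For wave numbers $\pm\alpha$ this follows from the spectral gap above $\phi$. For higher wave numbers it follows from $4\alpha^2>\alpha_c^2$. For odd functions of $y$, let $f>0$ be the first Dirichlet eigenfunction of $-\partial_y^2-K$ on $(0,1)$, with eigenvalue $\lambda$. Since $U''+KU=0$, we have $\lambda\int_0^1fU=-f'(1)U(1)>0$. In particular, $\|\Delta\psi_s\|\lesssim\|H\psi_s\|$.

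The profile $\Omega_*$ is a smooth function of $y^2$, with derivative $-KU/(2y)<0$. So every smooth even function of $y$ is a smooth function of $\Omega_*$. In particular $\Psi_*=G'(\Omega_*)$, where $G''(\Omega_*)=1/K$. Extend $G$ to $\R$ so that $c\le G''\le C$ and $|G'''|\le C$. Arnold's functional \cite{Arn}
\[
\mathcal E=\big\la G(\Omega)-G(\Omega_*)-\Psi_*\omega-\tfrac12\psi\omega,\ 1\big\ra
\]
is a Casimir minus the energy, up to a constant, and is therefore conserved.

\begin{lemma}\label{Lco}
Let $\eps_0=\|\bar\omega(0)\|+\|\omega(0)\|^2$, where the bar denotes the average in $x$. Whenever $\|\omega(t)\|$ is smaller than a fixed constant,
\begin{equation}\label{co}
c\|h\|^2-\mathcal E\le C\big(\mu|q|^2+|q|^3+\eps_0^2\big).
\end{equation}
\end{lemma}

\begin{proof}
In the spirit of \cite{WG}, we expand $G(\Omega)$ at the point $\Omega_1=\Omega_*+K\psi$. We have $\Omega-\Omega_1=H\psi$ and
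\begin{gather*}
G(\Omega_1)=G(\Omega_*)+K\Psi_*\psi+\tfrac12K\psi^2+O(|\psi|^3),\\
G'(\Omega_1)=\Psi_*+\psi+O(\psi^2).
\end{gather*}
Since $\|\psi\|_{L^\infty}\lesssim\|\omega\|$, this gives
\begin{equation}\label{E}
c\|H\psi\|^2-C\|\omega\|^3\le\mathcal E-\tfrac12\la H\psi,\psi\ra\le C\|H\psi\|^2+C\|\omega\|^3 .
\end{equation}
By the properties of the decomposition,
\begin{equation}\label{E2}
c\|h\|^2-\mathcal E\le C\big(\mu|q|^2+\|\psi_e\|^2+\|\omega\|^3\big).
\end{equation}

Each even Dirichlet eigenfunction $e_k=\cos((k+\frac12)\pi y)$ of $-\partial_y^2$ equals $\Gamma_k'(\Omega_*)$ for some $\Gamma_k$ with bounded second derivative. Conservation of $\int\Gamma_k(\Omega)$ gives
\[
|\la\omega,e_k\ra|\le C_k(\eps_0+\|\omega\|^2).
\]
Using this for finitely many $k$, we obtain for every $\delta>0$
\[
\|\psi_e\|\le\delta\|h\|+C_\delta(\eps_0+\|\omega\|^2).
\]
Insert this in \eqref{E2} with $\delta$ small. Since $\|\omega\|^3\lesssim|q|^3+\|\omega\|\|h\|^2$, estimate \eqref{co} follows.
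\end{proof}

\subsection{Proof of Theorem \ref{T3}}
{\bf Step 1.} Upper bound.
\smallskip

The maximum of $\Omega_*$ is $\Omega_*(0)$. The quantity $\|(\Omega-\Omega_*(0))_+\|$ is conserved, and initially it is at most $\eps$. Since $(K(0)-\mu)\phi(0)\ge c$, the function $\Omega_*+(K-\mu)\psi_c$ exceeds $\Omega_*(0)$ by $c|q|$ on a set of measure at least $c|q|^{1/2}$. Therefore
\[
|q|^{5/4}\lesssim\eps+\|h\| .
\]
We also have $\mathcal E\lesssim\eps^2$ and $\eps_0\lesssim\eps$. As long as $\|\omega\|$ is small, Lemma \ref{Lco} thus gives
\[
|q|^{5/2}+\|h\|^2\lesssim\eps^2+\mu|q|^2+|q|^3 .
\]
The cubic term is absorbed, and Young's inequality yields $|q|^{5/2}+\|h\|^2\lesssim\eps^2+\mu^5$. Hence $\|\omega\|\lesssim\mu^2+\eps^{4/5}$. By continuity this holds for all time.
\smallskip

{\bf Step 2.} Lower bound.
\smallskip

For the given data the solution is even, so $q$ is real. We have $\eps_0\lesssim\eps^2$, and $\mathcal E\le-c\mu\eps^2$ by \eqref{E}. Step 1 gives $|q|\lesssim\mu^2$. Then \eqref{co} implies $\|h\|^2+\mu\eps^2\lesssim\mu q^2$. Since $q(0)>0$, it follows that
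\[
q\gtrsim\eps,\qquad \|h\|\lesssim\mu^{1/2}q .
\]

Let $g=\Omega-(G')^{-1}(\Psi)=H\psi+O(\psi^2)$. Then $\partial_t\omega+u\cdot\nabla g=0$ and $\|g\|\lesssim\mu^{1/2}q$. Put
\[
\zeta=\frac{(1-\chi_0(y/\ell))\,\phi(y)}{U(y)}\,\sin\alpha x,\qquad V=-\la\omega,\zeta\ra=-\la h,\zeta\ra .
\]
The field $v=u-(U,0)$ satisfies $\sup_y\|v\|_{L^2_x}\lesssim q$. As in Lemma \ref{Lcl}, we get $|V|\lesssim(\mu/\ell)^{1/2}q$ and
\begin{align*}
V'&=-\alpha\la g,\phi\cos\alpha x\ra+\alpha\la g,\chi_0(y/\ell)\phi\cos\alpha x\ra-\la g,v\cdot\nabla\zeta\ra\\
&\ge\alpha\mu q\|\phi\cos\alpha x\|^2-Cq^2-C(\ell^{1/2}+q\ell^{-3/2})\mu^{1/2}q .
\end{align*}
Take $\ell=\kappa\mu$ with $\kappa$ small and fixed. As long as $q\le\kappa^2\mu^2$, the inequalities \eqref{ode} hold with $\nu=0$. As before, $q$ reaches $\kappa^2\mu^2$ before the time $C\mu^{-1}\log(1/\eps)$. Since $\|\psi\|\gtrsim q$, the proof is complete.\qed

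\begin{thebibliography}{99}
\bibitem{Arn} V. I. Arnold, \emph{On an a priori estimate in the theory of hydrodynamical stability}, Izv. Vyssh. Uchebn. Zaved. Mat. 54 (1966).
\bibitem{BMT} N. J. Balmforth, P. J. Morrison and J.-L. Thiffeault, \emph{Pattern formation in Hamiltonian systems with continuous spectra; a normal-form single-wave model}, arXiv:1303.0065.
\bibitem{BGS} C. Bardos, Y. Guo and W. Strauss, \emph{Stable and unstable ideal plane flows}, Chinese Ann. Math. Ser. B 23 (2002).
\bibitem{Bat} G. K. Batchelor, \emph{On steady laminar flow with closed streamlines at large Reynolds number}, J. Fluid Mech. 1 (1956).
\bibitem{BB} D. J. Benney and R. F. Bergeron, \emph{A new class of nonlinear waves in parallel flows}, Stud. Appl. Math. 48 (1969).
\bibitem{CJWZ} Q. Chen, H. Jia, D. Wei and Z. Zhang, \emph{Asymptotic stability of the Kolmogorov flow at high Reynolds numbers}, arXiv:2510.13181.
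\bibitem{CS} S. M. Churilov and I. G. Shukhman, \emph{The nonlinear development of disturbances in a zonal shear flow}, Geophys. Astrophys. Fluid Dyn. 38 (1987).
\bibitem{Cra} J. D. Crawford, \emph{Amplitude equations for electrostatic waves: universal singular behavior in the limit of weak instability}, Phys. Plasmas 2 (1995).
\bibitem{Elg} T. M. Elgindi, \emph{Remark on the stability of energy maximizers for the 2D Euler equation on $\T^2$}, Commun. Pure Appl. Anal. 23 (2024).
\bibitem{FPS} S. Friedlander, N. Pavlovi\'c and R. Shvydkoy, \emph{Nonlinear instability for the Navier--Stokes equations}, Comm. Math. Phys. 264 (2006).
\bibitem{GH} M. E. Goldstein and L. S. Hultgren, \emph{Nonlinear spatial evolution of an externally excited instability wave in a free shear layer}, J. Fluid Mech. 197 (1988).
\bibitem{GL} M. E. Goldstein and S. J. Leib, \emph{Nonlinear roll-up of externally excited free shear layers}, J. Fluid Mech. 191 (1988).
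\bibitem{Gre} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).
\bibitem{HS} P. Huerre and J. F. Scott, \emph{Effects of critical layer structure on the nonlinear evolution of waves in free shear layers}, Proc. Roy. Soc. London A 371 (1980).
\bibitem{Iud} V. I. Iudovich, \emph{Example of the generation of a secondary stationary or periodic flow when there is loss of stability of the laminar flow of a viscous incompressible fluid}, J. Appl. Math. Mech. 29 (1965).
\bibitem{LWZ} T. Li, D. Wei and Z. Zhang, \emph{Pseudospectral bound and transition threshold for the 3D Kolmogorov flow}, Comm. Pure Appl. Math. 73 (2020).
\bibitem{Lin1} Z. Lin, \emph{Instability of some ideal plane flows}, SIAM J. Math. Anal. 35 (2003).
\bibitem{Lin2} Z. Lin, \emph{Nonlinear instability of ideal plane flows}, Int. Math. Res. Not. (2004).
\bibitem{LX} Z. Lin and M. Xu, \emph{Metastability of Kolmogorov flows and inviscid damping of shear flows}, Arch. Ration. Mech. Anal. 231 (2019).
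\bibitem{Mar} C. Marchioro, \emph{An example of absence of turbulence for any Reynolds number}, Comm. Math. Phys. 105 (1986).
\bibitem{MS} L. D. Meshalkin and Ya. G. Sinai, \emph{Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid}, J. Appl. Math. Mech. 25 (1961).
\bibitem{OWM} T. M. O'Neil, J. H. Winfrey and J. H. Malmberg, \emph{Nonlinear interaction of a small cold beam and a plasma}, Phys. Fluids 14 (1971).
\bibitem{She} T. G. Shepherd, \emph{Rigorous bounds on the nonlinear saturation of instabilities to parallel shear flows}, J. Fluid Mech. 196 (1988).
\bibitem{WS} D. Wirosoetisno and T. G. Shepherd, \emph{Nonlinear stability of Euler flows in two-dimensional periodic domains}, Geophys. Astrophys. Fluid Dyn. 90 (1999).
\bibitem{WG} G. Wolansky and M. Ghil, \emph{An extension of Arnol'd's second stability theorem for the Euler equations}, Physica D 94 (1996).
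\end{thebibliography}

\end{document}
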